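# The honeycomb theorem on hyperbolic surfaces and on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hyperbolic honeycomb conjecture for closed surfaces: for every $k\ge7$, regular $k$-gons with $120^\circ$ angles have the least average perimeter among all tilings by tiles of the same area. The tiles may be curved, non-convex and non-congruent. The same argument removes the convexity hypothesis from Fejes Tóth's bound for partitions of the sphere into $N\ge 6$ equal areas. In particular, the cube is the unique least-perimeter partition of the sphere into six equal areas. No computer calculation is needed.

## 1. Introduction

Let $M$ be a closed hyperbolic surface ($K=-1$) or the unit sphere ($K=1$), with area $|M|$. Write $\operatorname{sn},\operatorname{cs},\operatorname{tn}$ for $\sinh,\cosh,\tanh$ when $K=-1$, and for $\sin,\cos,\tan$ when $K=1$.

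A *graph* $G\subset M$ is a finite embedded graph with piecewise $C^1$ edges; loops and multiple edges are allowed. Its *faces* are the components of $M\setminus G$. A face $C$ is *inessential* if $\pi_1(C)\to\pi_1(M)$ is trivial, for example if $C$ is a disc. Otherwise it is *essential*.

Given an area $A>0$, define $k$, $s$ and $P$ by
$$k=6-\frac{3KA}{\pi},\qquad \operatorname{cs}\frac s2=\frac{\cos(\pi/k)}{\cos(\pi/6)},\qquad P=ks .$$
When $k$ is an integer, the regular $k$-gon with $120^\circ$ angles has area $A$, side $s$ and perimeter $P$. We call $G$ a *regular honeycomb* if $k$ is an integer and, ignoring isolated points and vertices of degree two, $G$ is the edge graph of a tiling by these polygons. A regular honeycomb gives equality in
$$\operatorname{len}G\ \ge\ \frac{P}{2}\cdot\frac{|M|}{A}. \tag{H}$$

### Previous results

Hales [H1] proved the Euclidean honeycomb theorem. In [H2] he asked about extending it to hyperbolic geometry and to six regions on the sphere.

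*Hyperbolic surfaces.* Cox and Šešum proposed to prove that regular honeycombs are optimal by generalizing Hales's hexagonal isoperimetric inequality. Carroll et al. showed that the proposed inequality fails for $k>66$; see [HLPX, §4] for this history. The best previous result I know is due to Hirsch, Li, Petty and Xue [HLPX]: in a tiling by discs of average area $A$, *some* tile has perimeter at least $P$. This settles the case of congruent tiles. They state as open whether the *average* perimeter of tiles of area $A$ can be less than $P$.

*The sphere.* Fejes Tóth [FT] proved (H) for partitions into $N$ convex regions of equal area. Without convexity, the optimal partition was known for $N=2$ (the isoperimetric theorem), $N=3$ (Masters [Ma]), $N=4$ (Engelstein [E]) and $N=12$ (Hales [H2], using interval arithmetic). For general $N$ there is the lower bound $2\pi\sqrt{N-1}$ [E], and the leading asymptotics are known [MEMP]. The recent multi-bubble theorem [W] covers at most four regions on $\mathbb S^2$.

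### New results

**Theorem A.** *Let $M$ be a closed hyperbolic surface and let $A>0$. If every face of $G$ is inessential and has area at most $A$, then (H) holds. Equality holds exactly for regular honeycombs.*

This answers the question of [HLPX] for every real $k>6$.

**Theorem B.** *Let $M=\mathbb S^2$ and $0<A\le2\pi/3$. If every face of $G$ has area at most $A$, then (H) holds. Equality holds exactly for regular honeycombs.*

Theorem A needs some topological hypothesis, since a hyperbolic surface can be bisected by an arbitrarily short geodesic. The hypothesis can be dropped when the systole is large enough.

**Theorem C.** *Let $M$ be a closed orientable hyperbolic surface. Suppose that either*

1. $\operatorname{sys}M\ge\frac32\sqrt{4\pi A+A^2}$, *or*
2. $A=\pi/3$ *and* $\operatorname{sys}M\ge 5/2$.

*Then the conclusion of Theorem A holds for every graph whose faces have area at most $A$.*

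On a compact surface, least-perimeter partitions into prescribed areas exist and are bounded by finitely many constant-curvature arcs [Mo, Thm. 2.3, Cor. 3.3]. The Klein quartic has systole $3.936\ldots$ (see [KSV]). Hence we obtain the following, with no assumption on the connectedness or topology of the regions.

**Corollary.** *The unique least-perimeter partition of $\mathbb S^2$ into six equal areas is the cube, of length $12\arccos\frac13$. The least-perimeter partitions of the Klein quartic into 24 equal areas are exactly its tilings by regular $120^\circ$ heptagons.*

Five regions on the sphere, and non-periodic tilings of $\mathbb H^2$, are not treated here.

### Method

The starting point is Engelstein's idea in [E]. The ordinary isoperimetric inequality is within a few percent of being sharp for the conjectured optimum. Combined with a Gauss–Bonnet count of sides, it therefore leaves no room for small components.

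We show that this gap is below $6.1\%$ for all $k\ge4$ (Lemma 3). We use it to dispose of small faces, strongly bent edges and, on the sphere, oversized faces. To close the remaining gap, we replace Engelstein's pressures by *weights* on the two sides of each edge. A face of area $A$ needs total weight at least $\pi$ (Lemma 4), while the two weights of an edge are bounded by an affine function of its length (Lemma 6).

Signed areas and the deletion of edges are borrowed from Hales [H1, H2]. The weights are based on Steiner's device of attaching circular caps to the sides of a polygon.

### Notation

We assume $M$ is oriented; for Theorem A, pass to the orientation cover. Put
$$I(a)=\sqrt{4\pi a-Ka^2},\qquad B=I(A),\qquad \rho=\frac k6=1-\frac{KA}{2\pi}.$$
Thus $\rho>1$ in the hyperbolic case and $\frac23\le\rho<1$ on the sphere. If $r$ is the radius of the disc of area $A$, then $\rho=\operatorname{cs}r$ and $B=2\pi\operatorname{sn}r$.

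The isoperimetric inequality says that a set of area $a$ in $\mathbb H^2$ or $\mathbb S^2$ has perimeter at least $I(a)$, with equality only for discs. Sections 2–5 take place in $\mathbb H^2$ or $\mathbb S^2$.

## 2. Signed area and circular arcs

The signed area $\operatorname{Area}\Gamma$ of a closed curve is the integral of its winding number. On the sphere we use this only for curves shorter than $2\pi$. Such a curve lies in an open hemisphere, and we take the winding number to be zero outside that hemisphere.

**Lemma 1.** *Let closed curves $\Gamma_i$ have total length $L$, with $L<2\pi$ on the sphere, and let $a=\sum|\operatorname{Area}\Gamma_i|$. Then $a\le L$ and $I(a)\le L$. A single curve with $L=I(a)>0$ is a circle traversed once.*

*Proof.* Let $n_i$ be the winding number of $\Gamma_i$. Consider the sets $\{n_i\ge j\}$ and $\{n_i\le-j\}$ for $j\ge1$, and let $a_\nu$ be their areas. By the coarea formula their perimeters sum to at most $L$. Hence
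$$L\ge\sum I(a_\nu)\ge\sum a_\nu\ge a,$$
where on the sphere we used $a_\nu\le2\pi$. The function $I$ is increasing and strictly subadditive, on $[0,2\pi]$ in the spherical case. So $L\ge I(a)$. Equality forces a single non-null set, which is a disc whose boundary accounts for all the length. ∎

On the sphere, changing the hemisphere changes the signed area by a multiple of $4\pi$. Since $|\operatorname{Area}\Gamma|<2\pi$, the choice does not matter.

For a directed path $e$, let $x(e)$ be the signed area of $e$ followed by its reversed geodesic chord. On the sphere we require this loop to be shorter than $2\pi$. The reversed path $\bar e$ has $x(\bar e)=-x(e)$. If $\Gamma=e_1\cdots e_n$ is closed, then
$$\operatorname{Area}\Gamma=\operatorname{Area}(\text{polygon of chords})+\sum x(e_j). \tag{1}$$
On the sphere this holds whenever $\operatorname{len}\Gamma<2\pi$, because open hemispheres are convex.

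Fix two points at distance $2h>0$, with $h<\pi/2$ on the sphere. Place them at $\pm\operatorname{tn}(h/2)$ in the conformal model $2|dz|/(1+K|z|^2)$. The simple constant-curvature arcs joining them are nested Euclidean circular arcs.

For $u\ge0$ (with $u<2\pi$ on the sphere), exactly one of these arcs has $x=u$. Let $\ell(u)$ be its length and $\theta(u)$ the angle it makes with the chord. The semicircle has $\theta=\pi/2$, $\ell=\pi\operatorname{sn}h$ and $u=\pi|1-\operatorname{cs}h|$.

**Lemma 2.**

(a) *Every path between the two points with $x=u$ has length at least $\ell(u)$.*

(b) $\ell'(u)=\sin\theta/\operatorname{tn}h$.

(c) *If $\theta\le\pi/2$, then $u\le2\theta\,|1-\operatorname{cs}h|$.*

*Proof.* (a) The case $u=0$ is trivial. If the arc lies on a circle, append the rest of that circle to the path and apply Lemma 1.

Suppose the arc lies at distance $d$ from a geodesic of $\mathbb H^2$. Use Fermi coordinates with metric $\cosh^2y\,dv^2+dy^2$. The form $(\operatorname{sech}d+\tanh d\,\sinh y)\,dv$ has norm at most $1$ and equals arclength on the arc. Its differential is a constant multiple of the area form, so it has the same integral over the path as over the arc. For a horocycle, use $dv/y$ in the upper half-plane in the same way.

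(b) In the conformal model one computes that the arc has curvature $\kappa=\sin\theta/\operatorname{tn}h$. The first variation formula gives $\ell'=\kappa$.

(c) Gauss–Bonnet gives $Ku=2\theta-\kappa\ell$. The arc lies in $|z|\le\operatorname{tn}(h/2)$ and has Euclidean length $2\operatorname{tn}(h/2)\,\theta/\sin\theta$. Comparing the conformal factor with its value at the endpoints gives $K\ell\ge 2K\theta\operatorname{sn}h/\sin\theta$. Hence $u\le2K\theta(1-\operatorname{cs}h)$. ∎

## 3. The constants

Consider an isosceles triangle with base $2h$, legs $R$, apex angle $2\varphi$ and base angles $\frac\pi2-\psi$. On the sphere take $R\le\pi/2$. Its area is $T=2K(\varphi-\psi)$, and
$$\operatorname{sn}h=\operatorname{sn}R\sin\varphi,\quad \cos\varphi=\operatorname{cs}h\cos\psi,\quad \operatorname{tn}h=\operatorname{tn}R\sin\psi,\quad \tan\psi=\operatorname{cs}R\tan\varphi. \tag{2}$$
Define $f(R)=K(1-\rho\operatorname{cs}R)/\operatorname{sn}R>0$. Direct calculation gives
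$$f(R)^2=\operatorname{sn}^2r+\frac{(\rho-\operatorname{cs}R)^2}{\operatorname{sn}^2R},\qquad f'(R)=\frac{K(\rho-\operatorname{cs}R)}{\operatorname{sn}^2R}. \tag{3}$$
So $f\ge\operatorname{sn}r$, and $f$ increases for $R\ge r$.

The triangle with $\varphi=\pi/k$ and $\psi=\pi/6$ has base $s$. Let $R_*$ be its leg, and set
$$\eta=\frac{\sqrt3}{2}\,\frac{\operatorname{sn}r}{f(R_*)},\qquad \varepsilon=1-\frac{\eta P}{B},\qquad b=\frac\varepsilon\rho,\qquad m(l)=\pi\Big(\frac b6+\frac{\eta\, l}{B}\Big).$$
Note that $m(s)=\pi/k$.

**Lemma 3.**

(a) *If $\psi=\rho\varphi$ and $0<\varphi,\psi<\pi/2$, then $\varphi\le m(2h)$, with equality only when $2h=s$.*

(b) *We have*
$$0.856<\eta<1,\qquad 1\le P/B<1.061,\qquad 0.091<\varepsilon\le1-\eta<0.144 .$$

*Proof.* (a) Along the family $\psi=\rho\varphi$ we have $\operatorname{cs}R=\tan\rho\varphi/\tan\varphi$, which tends to $\rho$ as $\varphi\to0$. Its logarithmic derivative is $2\rho/\sin2\rho\varphi-2/\sin2\varphi$. This has the sign of $\rho-1$, since $z/\sin z$ increases on $(0,\pi)$. So in both geometries $R$ increases with $\varphi$, starting from $r$.

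Differentiating $\operatorname{cs}h=\cos\varphi/\cos\rho\varphi$ and using (2) gives
$$\frac{dh}{d\varphi}=\frac{f(R)}{\cos\rho\varphi}. \tag{4}$$
This is strictly increasing, so $\varphi$ is a strictly concave function of $2h$. By (4), $m$ is its tangent line at $s$.

(b) Let $\gamma_*=\operatorname{cs}R_*=3^{-1/2}\cot(\pi/(6\rho))$. As a function of $\rho$ this is increasing, and it equals $1$ at $\rho=1$. It is concave, because $\cot z=1/z-\sum_{j\ge1} c_jz^{2j-1}$ with all $c_j>0$.

Hence the secant slope $v=(1-\gamma_*)/(1-\rho)$ is at most its value $3-\sqrt3$ at $\rho=2/3$. Also $v\ge1$, since $R_*\ge r$. By (3),
$$\frac{f(R_*)^2}{\operatorname{sn}^2r}=1+\frac{(v-1)^2}{v(1+\rho)(1+\gamma_*)}\le1+\frac{(2-\sqrt3)^2}{(3-\sqrt3)\cdot\frac53\,(1+3^{-1/2})}<1.0216 .$$
This gives $\eta>0.8568$.

Next, $P/B$ is the mean of $(dh/d\varphi)/\operatorname{sn}r$ over $[0,\pi/k]$. Since $\int_0^{\pi/6}\sec\psi\,d\psi=\frac12\ln3$, formula (4) gives
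$$1\le\frac PB\le\frac{3\ln3}{\pi}\cdot\frac{f(R_*)}{\operatorname{sn}r}<1.061 .$$
Therefore $1-\eta\ge\varepsilon\ge1-\frac{3\sqrt3\ln3}{2\pi}>0.091$. ∎

## 4. Weights and the face inequality

On the cone $\varphi\ge0,\ y\ge0,\ Ky\le2(1+\rho)\varphi$, define
$$\Psi(\varphi,y)=\sqrt{\big(\varphi A/\pi+y\big)\big(2(1+\rho)\varphi-Ky\big)} .$$
This function increases with $\varphi$, and it is superadditive by Cauchy–Schwarz. A circular sector of angle $2\varphi$ and area $\varphi A/\pi+y$ has arc length $\Psi(\varphi,y)$. In particular $\Psi(\varphi,0)=\varphi B/\pi$.

**Definition.** A number $\varphi\ge0$ is an *admissible weight* for a directed path $e$ if there are a number $y$, with $(\varphi,y)$ in the cone, and a path $e'$ with the same endpoints as $e$, such that
$$x(e')\ge x(e)+y,\qquad \operatorname{len}e'\le\Psi(\varphi,y).$$

Any number larger than an admissible weight is admissible. Taking $e'=e$ and $y=0$ shows that $\pi\operatorname{len}(e)/B$ is always admissible. For edges of a graph in $M$, we apply the definition to lifts.

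The *sides* of a face $C$ are the directed edges having $C$ on their left. They form the boundary walks of $C$. Let $L(C)$ be their total length, let $a(C)$ be the area of $C$, and put
$$q(C)=\min\{a(C)/A,\ 1\}.$$

**Lemma 4 (face inequality).** *Let $C$ be an inessential face. On the sphere, assume $a(C)\le4\pi-2A$ and $L(C)<I(2A)$. Suppose the sides of $C$ have admissible weights with sum $\pi t$, where $t<1$. Then, with $q=q(C)$,*
$$t\ \ge\ \min\Big\{\frac{I(qA)}B,\ \ q+\frac{1-q}\rho\Big\}.$$
*In particular $q<1$.*

*Proof.* Lift $C$ to the universal cover and let $\Gamma_i$ be its boundary walks. We first check that
$$a(C)=\sum\operatorname{Area}\Gamma_i. \tag{5}$$
In $\mathbb H^2$ this is Stokes' theorem. On the sphere it holds modulo $4\pi$. There Lemma 1 gives $\sum|\operatorname{Area}\Gamma_i|<2A$, and $0<a(C)\le4\pi-2A$, so it holds exactly.

Replace each side $e$ by its path $e'$, and let $Y$ be the sum of the numbers $y$. By superadditivity, the new closed curves have total length at most $\Psi(\pi t,Y)$. On the sphere this is at most $2\pi t<2\pi$, by the AM–GM inequality. By (1) and (5), their total signed area is at least $qA+Y$.

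Lemma 1 now gives $I(qA+Y)\le\Psi(\pi t,Y)$. Squaring and cancelling $-KY^2$ yields
$$I(qA)^2+4\pi\rho Y\Big(q+\frac{1-q}\rho\Big)\ \le\ t^2B^2+4\pi\rho Y\,t .$$
This is impossible if $t$ is less than both quantities in the minimum. ∎

## 5. The edge inequality

### Weights from sectors

Fix a chord of length $2h>0$, with $h<\pi/2$ on the sphere, and put $H=\operatorname{sn}r\operatorname{tn}h$. Regard $R$, $\psi$ and $T$ as functions of $\varphi$ through (2). We now allow $\varphi\ge\pi/2$; for $\varphi>\pi/2$ the apex is on the other side of the chord, $\psi>\pi/2$ and $T<0$. Define $\varphi_0$ and $\varphi_1$ as follows.

- In $\mathbb H^2$ let $\varphi_0=0$, where $R=\infty$. On the sphere let $\varphi_0=h$, where $R=\pi/2$.
- If $h\le r$, let $\varphi_1\le\pi/2$ be the angle at which $R=r$. If $h>r$, let $\varphi_1=\pi-\varphi_0$.

Then $R\ge r$ on $[\varphi_0,\varphi_1]$. On this interval set
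$$F(\varphi)=\varphi A/\pi-T=2K(\psi-\rho\varphi).$$
From (2), $d\psi/d\varphi=1/\operatorname{cs}R$ and $dR/d\varphi=-\operatorname{tn}R\cot\varphi$. Since $R\ge h$, we get
$$F'=2f(R)\operatorname{tn}R\ \ge\ 2H,\qquad F''=-\frac{2\operatorname{tn}^2R\,\cot\varphi}{\operatorname{cs}R}. \tag{6}$$

We have $F(\varphi_0)<0$; on the sphere, $F(\varphi_0)=-2\rho h$. Put $u_1=F(\varphi_1)$, which is positive. Indeed, if $h>r$, then $u_1=A-F(\varphi_0)$. If $h\le r$, then $u_1$ is the area between the chord and the minor arc of radius $r$; in this case $\varphi_1=\pi\ell(u_1)/B$.

Define a continuous nondecreasing function by
$$w(u)=\begin{cases}\varphi_0,&u\le F(\varphi_0),\\ F^{-1}(u),&F(\varphi_0)\le u<u_1,\\ \pi\ell(u)/B,&u\ge u_1\quad(\text{only when }h\le r).\end{cases}$$

**The weight $w(u)$ is admissible for every path on this chord with $x=u$.** In the third range, take $e'$ to be the arc of Lemma 2 and $y=0$.

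In the first two ranges, put $\varphi=w(u)$. Let $e'$ be the arc of the sector with angle $2\varphi$ and radius $R$, and let $S$ be the area of that sector. Then $y=S-\varphi A/\pi$ is nonnegative, because $R\ge r$. Moreover
$$\operatorname{len}e'=\Psi(\varphi,y),\qquad x(e')=S-T=F(\varphi)+y\ge u+y .$$
When $\varphi=0$ the sector is horocyclic, and its area and arc length both equal $2\sinh h$.

Since $F=0$ means $\psi=\rho\varphi$, Lemma 3(a) gives
$$w(0)\le m(2h),\qquad\text{with equality only if }2h=s. \tag{7}$$

**Lemma 5.** *For $F(\varphi_0)<u<u_1$,*
$$0\le w'\le\frac1{2H},\qquad J:=4H\,|1-\operatorname{cs}h|\,w''\le\frac45 .$$

*Proof.* The first assertion follows from (6), which also gives
$$w''=\frac{\cot\varphi}{4f(R)^3\operatorname{sn}R}.$$
So we may assume $\varphi<\pi/2$. Then $\cot\varphi=\sqrt{\operatorname{sn}^2R-\operatorname{sn}^2h}/\operatorname{sn}h$. Put
$$(\gamma,g,Z)=\begin{cases}(\operatorname{sech}R,\ \operatorname{sech}h,\ \rho-\gamma),&K=-1,\\ (\cos R,\ \cos h,\ 1-\rho\gamma),&K=1.\end{cases}$$
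In both cases $0<\gamma<g<1$, and substitution gives
$$J^2=|1-\rho^2|\,(1-\gamma^2)^2\,(1-g)^2\,(1-\gamma^2/g^2)\,Z^{-6}.$$
Applying AM–GM twice,
$$(1-g)^2\Big(1-\frac{\gamma^2}{g^2}\Big)\le\Big(1-\frac{2g+\gamma^2/g^2}3\Big)^3\le(1-\gamma^{2/3})^3 .$$
With $\zeta=\gamma^{1/3}$ we have $(1-\gamma)/(1-\gamma^{2/3})=1+\zeta^2/(1+\zeta)\ge1+\gamma/2$. Hence
$$J^2\le|1-\rho^2|\,\omega(\gamma)\,\frac{(1-\gamma)^5}{Z^6},\qquad \omega(\gamma)=\frac{(1+\gamma)^2}{(1+\gamma/2)^3}. \tag{8}$$
Here $\omega'/\omega=\frac{1-\gamma}{(1+\gamma)(2+\gamma)}\in[0,\frac12]$, so $\omega\le\omega(1)=\frac{32}{27}$. There are three cases.

*Case $\rho>1$.* With $v=(\rho-1)/(1-\gamma)$, (8) gives
$$J^2\le\frac{32}{27}\cdot\frac{v(2+v)}{(1+v)^6}\le\frac{32}{81}.$$

*Case $\frac23\le\rho\le\frac34$.* The logarithmic $\gamma$-derivative of the bound in (8) is at most $\frac12+\frac{6\rho-5}{1-\gamma}\le0$. So $J^2\le1-\rho^2\le\frac59$.

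*Case $\frac34\le\rho<1$.* Write $Z=(1-\rho)+\rho(1-\gamma)$. AM–GM gives $Z^6\ge6^6\,5^{-5}(1-\rho)\rho^5(1-\gamma)^5$. So
$$J^2\le\frac{32}{27}\cdot\frac{5^5}{6^6}\cdot\frac{1+\rho}{\rho^5}<0.59 .$$

In every case $J^2<0.64$. ∎

**Lemma 6 (edge inequality).** *Let $e$ be a path of length $l>0$, with $l\le P/2$ on the sphere. Then $e$ and $\bar e$ have admissible weights whose sum is at most $2m(l)$. The sum can be made strictly smaller unless $e$ is a geodesic segment of length $s$.*

*Proof.* On the sphere $\sin r\le\sqrt5/3$, so $l\le1.061\,\pi\sin r<0.8\pi$. Thus $x(e)$ is defined.

Orient $e$ so that $x=x(e)\ge0$, and let $2h$ be the length of its chord. If the weight $0$ is admissible for $\bar e$, we are done, because $\pi l/B<2m(l)$. This covers the case $h=0$, by taking a constant path. It also covers the case $K=-1$, $x\ge-F(0)$. Exclude these two cases from now on. By Lemma 2(a), $l\ge\ell(x)$.

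*Case 1: $\theta(x)\ge\pi/2$.* Then $l\ge\pi\operatorname{sn}h$, and we claim $2h\le0.8\,l$. This is clear in $\mathbb H^2$. On the sphere, $\sin h<0.8$ gives $h<1.16\sin h$, and the claim follows.

Give $e$ the weight $\pi l/B$, and give $\bar e$ the weight $w(-x)\le w(0)\le m(0.8\,l)$. Since $1+0.8\eta<2\eta$, the sum is less than $2m(l)$.

*Case 2: $\theta(x)<\pi/2$.* We check that $w(x)$ is defined, that is, $x<u_1$ when $h>r$. In $\mathbb H^2$ we have $x<-F(0)<u_1$. On the sphere,
$$x<\pi(1-\cos h)\le2h\le A+2\rho h=u_1 .$$

Now put
$$W(u)=w(u)+w(-u)-2m(\ell(u)),\qquad 0\le u\le x .$$
By Lemma 2(b), except at finitely many points,
$$W'(u)=w'(u)-w'(-u)-\frac{\eta\sin\theta}{H},\qquad\theta=\theta(u).$$
We show that this is negative for $u>0$. We use $\eta\sin\frac58>0.856\cdot0.585>\frac12$.

- If $u>u_1$, then $w'(u)=\sin\theta/(2H)<\eta\sin\theta/H$.
- If $u<u_1$ and $\theta\ge\frac58$, then $w'(u)\le1/(2H)<\eta\sin\theta/H$.
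- Suppose $u<u_1$ and $\theta<\frac58$. On $[-u,u]$ the function $w'$ is continuous and piecewise $C^1$. Indeed, in $\mathbb H^2$ we have $-u>F(\varphi_0)$, and on the sphere $w'\to0$ at $F(\varphi_0)$ by (6). Lemmas 5 and 2(c) give
$$w'(u)-w'(-u)\le\frac{2u\cdot\frac45}{4H|1-\operatorname{cs}h|}\le\frac{4\theta}{5H}<\frac{\eta\sin\theta}H .$$
The last inequality holds at $\theta=\frac58$, and hence for smaller $\theta>0$ by concavity of the sine.

So $W$ is strictly decreasing, and $W(0)\le0$ by (7). Therefore $w(x)+w(-x)\le2m(\ell(x))\le2m(l)$. Equality requires $x=0$ and $l=2h=s$. ∎

## 6. Reduced graphs

For any graph $G\subset M$, define
$$\Delta(G)=\frac{2\eta}B\operatorname{len}G-b\,\chi(M)-(1-b)\sum_{C\text{ inessential}}q(C)-\frac{2\eta-1}B\sum_{C\text{ essential}}L(C).$$
Gauss–Bonnet gives $\chi(M)=(1-\rho)|M|/A$. Since $1-b\rho=\eta P/B$, it follows that
$$b\,\chi(M)+(1-b)\frac{|M|}A=\frac{\eta P}B\cdot\frac{|M|}A. \tag{9}$$

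Call $G$ *reduced* if the following hold.

- **(R1)** Every vertex has degree at least $3$.
- **(R2)** Every side of an inessential face $C$ is shorter than $q(C)B$. On the sphere, its length is moreover at most $q(C)P/2$.
- **(R3)** On the sphere, every face has area at most $4\pi-2A$.

**Proposition 7.** *If $G$ is reduced, then $\Delta(G)\ge0$, with equality only for a regular honeycomb.*

*Proof.* For an edge of length $l$, the number $\mu=\max\{m(l),\pi l/B\}$ is admissible in both directions. Take the weights of Lemma 6 and lower to $\mu$ any that exceeds $\mu$. Then raise them, keeping both at most $\mu$, until their sum is exactly $2m(l)$. Each resulting weight $\varphi$ is admissible and at least $2m(l)-\mu$. That is,
$$\frac\varphi\pi\ \ge\ \frac b6+(2\eta-1)\frac lB+\min\Big\{\frac b6,\ (1-\eta)\frac lB\Big\}. \tag{10}$$

Let $\pi t(C)$ be the total weight of the sides of $C$. If $G$ has $V$ vertices and $E$ edges, then
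$$\sum_C t(C)=\frac{bE}3+\frac{2\eta}B\operatorname{len}G .$$
Euler's formula $\chi(M)=V-E+\sum\chi(C)$ and (R1) give $E/3\le\sum\chi(C)-\chi(M)$. Hence
$$\frac{2\eta}B\operatorname{len}G-b\,\chi(M)\ \ge\ \sum_C\big(t(C)-b\,\chi(C)\big). \tag{11}$$

An essential face has $\chi(C)\le0$, so (10) gives
$$t(C)-b\chi(C)>(2\eta-1)L(C)/B .$$
This is strict even if $C$ has no sides, since then $C=M$ and $\chi(C)<0$.

An inessential face has $\chi(C)\le1$. So $\Delta(G)\ge0$ will follow from (11) once we show that every inessential face satisfies
$$t\ \ge\ q+b(1-q),\qquad\text{strictly if }q<1. \tag{12}$$
Fix such a face, with $n$ sides and perimeter $L$.

**Step 1: on the sphere, $L\ge I(2A)$ implies $t>1$.** We have
$$I(2A)/B=2\sqrt{\rho/(1+\rho)}>1.264 .$$
So $L>P$, and $n\ge3$ by (R2). The minimum in (10) is at least $bl/(3P)$, because $l\le P/2$ and $(1-\eta)/B\ge\varepsilon/P\ge b/(3P)$. Summing (10) over the sides gives
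$$t\ \ge\ \frac{5b}6+(2\eta-1)\frac{I(2A)}B\ \ge\ \frac{0.075}\rho+1.424\sqrt{\frac\rho{1+\rho}} .$$
The right side exceeds $1.01$ at $\rho=\frac23$. Its derivative on $[\frac23,1]$ is at least $0.25-0.17>0$. So $t>1$.

Consequently, in both geometries, a face with $t\le1$ meets the hypotheses that Lemma 4 places on the face. In particular (12) holds when $q=1$.

**Step 2: small faces.** Suppose that $q<1$ and $t\le q+b(1-q)$. Put $p=I(qA)/B$. Since $b<1/\rho$, Lemma 4 gives
$$p-q\le b(1-q).$$
On the other hand, the formula for $I$ gives $p^2-q^2=2q(1-q)/(1+\rho)$. Dividing, we obtain
$$\frac pq\ \ge\ \frac2{\varepsilon(1+1/\rho)}-1\ >\ \begin{cases}5.9,&K=-1,\\4.5,&K=1.\end{cases}$$
The isoperimetric inequality gives $L\ge pB$. By (R2), $n>5.9$ in the hyperbolic case and $n>9B/P>8$ on the sphere. So $n\ge6$.

Also $q<p-q\le b$. Hence every side satisfies $(1-\eta)l/B<0.144\,b<b/6$, and (10) shows that its weight is at least $m(l)$. Therefore
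$$t\ \ge\ \frac{nb}6+\frac{\eta L}B\ \ge\ b+\eta p\ >\ b+q ,$$
a contradiction. This proves (12), and so $\Delta(G)\ge0$.

**Step 3: equality.** Suppose $\Delta(G)=0$. Then all vertices have degree $3$, and every face is a disc with $q=t=1$. By Lemma 4, no weight can be lowered while remaining admissible. By Lemma 6, every edge is therefore a geodesic segment of length $s$.

For such an edge, $w(0)=\pi/k$ is admissible in both directions, and the two weights sum to $2\pi/k$. So every weight equals $\pi/k$, and every face has exactly $k$ sides.

Replace the sides of a lifted face by the arcs of the corresponding sectors of radius $R_*$. The resulting closed curve has the same length as a circle of radius $R_*$. By (1) and (5), its signed area is the area of that circle plus $a(C)-A\ge0$. By Lemma 1 it is such a circle. So the face is the regular $k$-gon of side $s$. ∎

## 7. Proofs of the theorems

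We may always erase isolated vertices and suppress vertices of degree two, except for the last vertex on a component that is a simple closed curve. This changes none of the quantities involved.

### Proof of Theorem A

We prove the following statement.

> $(\ast)$ *Every graph in a closed oriented hyperbolic surface has $\Delta(G)\ge0$, with equality only for a regular honeycomb.*

Theorem A follows from $(\ast)$ and (9), since under its hypotheses $\sum q(C)=|M|/A$.

Call $(1-b)q(C)$ the *credit* of an inessential face, and $(2\eta-1)L(C)/B$ the credit of an essential face. Deleting an edge of length $l$ strictly lowers $\Delta$ if the total credit falls by less than $2\eta l/B$. This happens for each of the following deletions.

1. *The edge has an endpoint of degree one.* Remove that endpoint too. The face keeps its area and type, so the credit falls by at most $2(2\eta-1)l/B$.
2. *The edge has essential faces on both sides.* The credit falls by $2(2\eta-1)l/B$.
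3. *The edge is a side of an inessential face $C$, and $l\ge q(C)B$.* Let $C'$ be the face on the other side.
   - If $C'=C$, at most the credit of $C$ is lost.
   - If $C'\ne C$ is inessential, the merged face is inessential by van Kampen's theorem. Again at most the credit of $C$ is lost.
   - If $C'$ is essential, so is the merged face, and its perimeter is at least $L(C')-l$. The loss is at most $(1-b)q(C)+(2\eta-1)l/B<2\eta l/B$.

Perform these deletions as long as possible. We claim that no component of the final graph is a simple closed curve. Such a curve would border an inessential face, since deletion 2 is unavailable. So it would be null-homotopic and bound a disc. The face $C$ just inside it would be inessential, and the curve would have length at least $I(a(C))\ge q(C)B$. Deletion 3 would then apply.

The final graph is therefore reduced, and Proposition 7 gives $\Delta(G)\ge0$. If $\Delta(G)=0$, no deletion took place, so $G$ is a regular honeycomb. ∎

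### Proof of Theorem B

Put $\Delta^\circ(G)=2\operatorname{len}G-P\sum q(C)$. It suffices to show that every graph satisfying (R3) has $\Delta^\circ\ge0$, with equality only for a regular honeycomb. We use induction on the number of edges.

An edge with the same face on both sides can be deleted. This preserves (R3) and strictly lowers $\Delta^\circ$.

Next suppose an edge separates distinct faces $C$ and $C'$, and has length greater than $q(C)P/2$. If $a(C)+a(C')\le4\pi-2A$, deleting it again preserves (R3) and strictly lowers $\Delta^\circ$.

If instead $a(C)+a(C')>4\pi-2A$, we use Engelstein's perimeter budget directly. The other faces have total area less than $2A$, so $\sum q<4$. Every face has $L\ge I(a)\ge qB$. The larger of $C$ and $C'$ has area in $[2A,\,4\pi-2A]$, so its perimeter is at least $I(2A)>1.264B$. Hence
$$\Delta^\circ(G)>0.264B-4(P-B)>0.264B-0.244B>0 .$$

It remains to treat graphs with no edge of either kind. Such a graph has no component that is a simple closed curve. Indeed, that curve would bound a disc of area at most $2\pi$, and for the face $C$ just inside it the curve would have length at least $q(C)B>q(C)P/2$.

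So $G$ is reduced. Since $\chi(M)=(1-\rho)|M|/A\ge(1-\rho)\sum q$, we have
$$\frac\eta B\,\Delta^\circ(G)\ge\Delta(G).$$
Proposition 7 completes the proof. ∎

### Proof of Theorem C

By $(\ast)$ and (9), it suffices to show that every essential face $C$ of area at most $A$ satisfies
$$(2\eta-1)L(C)/B\ge1-b. \tag{13}$$

Suppose first that at most one boundary walk of $C$ is homotopically nontrivial. Push the boundary walks slightly into $C$, and fill in the discs bounded by the trivial ones. The result is isotopic to a surface $C^*$ that is either $M$ or a subsurface with one geodesic boundary curve. By Gauss–Bonnet, $|C^*|\ge2\pi$.

Contracting a trivial walk sweeps out signed area at most its length in absolute value, by Lemma 1. The same holds for moving a nontrivial walk to its geodesic: in the corresponding cyclic cover, the area form has the primitive $\pm\sinh y\,dv$, which has norm less than $1$ and vanishes on the geodesic. Hence in this situation
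$$L(C)\ge|C^*|-A. \tag{14}$$

*Under hypothesis 1.* If $C$ has a nontrivial boundary walk, then $L(C)\ge\operatorname{sys}M$. Otherwise $C^*=M$. We have $|M|\ge4\pi$ and $|M|\ge\pi(\operatorname{sys}M)^2/4$, so $|M|\ge\pi\operatorname{sys}M$. Since $A<B<\operatorname{sys}M$, (14) again gives $L(C)\ge\operatorname{sys}M$. Thus
$$(2\eta-1)L(C)/B\ge0.712\cdot\tfrac32>1 .$$

*Under hypothesis 2.* If $C$ has at least two nontrivial boundary walks, then $L(C)\ge5$. Otherwise (14) gives $L(C)\ge5\pi/3>5$. Here $B=\sqrt{13}\,\pi/3<3.78$ and $b>0.078$. Thus
$$(2\eta-1)L(C)/B>0.94>1-b .$$

This proves (13) in both cases. ∎

## References

- **[E]** M. Engelstein, *The least-perimeter partition of a sphere into four equal areas*, Discrete Comput. Geom. 44 (2010); arXiv:0903.4097.
- **[FT]** L. Fejes Tóth, *Über das kürzeste Kurvennetz, das eine Kugeloberfläche in flächengleiche konvexe Teile zerlegt*, Mat. Term.-tud. Értesítő 62 (1943), 349–354.
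- **[H1]** T. C. Hales, *The honeycomb conjecture*, Discrete Comput. Geom. 25 (2001), 1–22.
- **[H2]** T. C. Hales, *The honeycomb problem on the sphere*, arXiv:math/0211234.
- **[HLPX]** J. Hirsch, K. Li, J. Petty, C. Xue, *Certain hyperbolic regular polygonal tiles are isoperimetric*, arXiv:1910.12966.
- **[KSV]** M. Katz, M. Schaps, U. Vishne, *Logarithmic growth of systole of arithmetic Riemann surfaces along congruence subgroups*, J. Differential Geom. 76 (2007).
- **[Ma]** J. Masters, *The perimeter-minimizing enclosure of two areas in $S^2$*, Real Anal. Exchange 22 (1996/97).
- **[MEMP]** Q. Maurmann, M. Engelstein, A. Marcuccio, T. Pritchard, *Asymptotics of perimeter-minimizing partitions*, Canad. Math. Bull. 53 (2010).
- **[Mo]** F. Morgan, *Soap bubbles in $\mathbb R^2$ and in surfaces*, Pacific J. Math. 165 (1994), 347–361.
- **[W]** Z. Wang, *Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue*, arXiv:2612.10723.
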